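\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}
\def\eps{\varepsilon}\def\d{\partial}\def\O{\mathcal O}
\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Shadowing in geometric optics]{Shadowing and non-uniqueness in
supercritical geometric optics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semi-classical cubic Schr\"odinger equation in $\R^n$, $n\ge2$,
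for times of order one. We prove that every compactly supported approximate
solution with error $\O(\eps^\infty)$ is $\O(\eps^\infty)$-close to an exact
solution. No stability, analyticity or sign condition is needed: instabilities
are cancelled by the beats of fast, weak waves placed in the initial data. With
this result we follow a class of smooth WKB states beyond the breakdown of the
Euler equations. We show that from then on, the Wigner measure is not
determined by the initial data modulo $\O(\eps^\infty)$, and that the
semi-classical limit may fail to exist at every time of an interval.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Presentation}
This paper deals with the limit $\eps\to0$ in
\begin{equation}\label{eq:nls}
i\eps\d_tu^\eps+\frac{\eps^2}{2}\Delta u^\eps=\lambda|u^\eps|^2u^\eps
\quad;\quad u^\eps_{\mid t=0}=a_0^\eps e^{i\phi_0/\eps},
\end{equation}
where $x\in\R^n$, $\lambda=\pm1$, the phase $\phi_0$ is real, and
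$a_0^\eps\to a_0$. For $\lambda=1$, the ansatz $ae^{i\phi/\eps}$ leads to the
Euler equations for $(\rho,v)=(|a|^2,\nabla\phi)$:
\begin{equation}\label{eq:euler}
\d_t\rho+\DIV(\rho v)=0\quad;\quad \d_tv+v\cdot\nabla v+\nabla\rho=0 .
\end{equation}
Their solution is smooth up to a time $T^*$, which is finite in general.
Before $T^*$, the limit is well understood. It was justified by E.~Grenier
\cite{Gr98}, then for higher powers in the presence of vacuum by T.~Alazard and
R.~Carles \cite{AC}, and by D.~Chiron and F.~Rousset \cite{CR}. In particular,
all data $a_0^\eps=a_0+\O(\eps)$ yield the same Wigner measure,
$\rho\,dx\otimes\delta(\xi-v)$. Two problems lie beyond this theory.

The first one is to justify geometric optics \emph{without stability}. The
works above rest on an energy estimate which is uniform in $\eps$. In the
focusing case, or when several phases are present, perturbations may grow like
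$e^{ct/\eps}$, and an error $\O(\eps^\infty)$ is then of no use. The known
remedy is to work with analytic data for a short time, so that the error is
exponentially small; see \cite{Ge,Th}, and \cite{DS,BKS} for Whitham's
modulation theory. For smooth data, multiphase expansions are justified in
\cite{CDS}, where the nonlinearity is weakened by a factor $\eps$.

The second problem is to understand \emph{what happens after $T^*$}. For
$n=1$, inverse scattering gives the limit for all times, for suitable data
\cite{JLM}. A conjectural description of the vicinity of the breaking point,
without integrability, is given in \cite{DGKM}. For genuinely
multi-dimensional data, we know of no result at a fixed time $t>T^*$, not even
on whether the limit is determined by the data.

For $n\ge2$, we give a general answer to the first problem, provided that the
data may be modified by $\O(\eps^\infty)$: \emph{all} approximate solutions are
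close to exact ones. We then use it to address the second problem.

\subsection{Main results}
We write $f^\eps=\O(\eps^\infty)$ in a Fr\'echet space when each seminorm of
$f^\eps$ is $\O(\eps^N)$ for all $N$. The Schwartz space is denoted by
$\mathcal S$.

\begin{assumption}\label{assu:app}
The times $T^\eps$ are bounded, and the functions
$U^\eps\in C^\infty([0,T^\eps]\times\R^n)$ are supported in a fixed ball of
$\R^n$. Each derivative of $U^\eps$ is bounded by some power of $1/\eps$, and
for all $s$,
\[
\sup_{0\le t\le T^\eps}\Big\|i\eps\d_tU^\eps+\frac{\eps^2}{2}\Delta U^\eps
-\lambda|U^\eps|^2U^\eps\Big\|_{H^s}=\O(\eps^\infty).
\]
\end{assumption}

\begin{theorem}\label{theo:shadow}
Let $n\ge2$, $\lambda=\pm1$, and let Assumption~\ref{assu:app} hold. For small
$\eps$, the equation in \eqref{eq:nls} has a solution
$u^\eps\in C([0,T^\eps];H^\infty)$ such that
$u^\eps(0)-U^\eps(0)=\O(\eps^\infty)$ in $\mathcal S$, and
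\[
\sup_{0\le t\le T^\eps}\|u^\eps(t)-U^\eps(t)\|_{H^s}=\O(\eps^\infty),
\quad\forall s\ge0 .
\]
\end{theorem}

\begin{remark}
Nothing is assumed on the structure of $U^\eps$, nor on the linearized
equation. The statement is the analogue of a shadowing lemma, with no
hyperbolicity. It is not a stability result: $u^\eps(0)$ depends on $U^\eps$
over the whole time interval.
\end{remark}

We apply this theorem to the collision of two spherical shells.

\begin{assumption}\label{assu:shells}
We have $\lambda=1$ and $a_0(x)=\eta\,(f_++f_-)(|x|)$, where $\eta>0$, the
functions $f_\pm\in C_0^\infty(\R)$ are nonnegative, and $\{f_\pm>0\}$ is a
nonempty interval $\mathcal I_\pm$. For some $T>0$, we have
$\mathcal I_+\subset\,]2T+1,\infty[$, and $\mathcal I_-$ lies to the right of
$\mathcal I_+$, at a distance belonging to $]0,2T[$. The phase
$\phi_0\in C_0^\infty(\R^n)$ is equal to $\pm|x|$ for $|x|\in\mathcal I_\pm$.
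\end{assumption}

These are smooth single-phase data, of the type considered in \cite{Gr98,AC}.
The parameter $\eta$ will be small, but independent of $\eps$. Given two phases
$\Phi_\pm$, we set
\[
\Phi_p=\frac{1+p}{2}\Phi_++\frac{1-p}{2}\Phi_-,\qquad p\in\Z .
\]

\begin{theorem}\label{theo:two}
Let $n\ge2$, and let Assumption~\ref{assu:shells} hold with $\eta$ small
enough. There exist data $a_0^\eps=a_0+\O(\eps^\infty)$ in $\mathcal S$ for
which the solution to \eqref{eq:nls} is defined on $[0,T]$, and
\begin{equation}\label{eq:two}
u^\eps=\sum_{p\ \mathrm{odd}}c_p^\eps(t,|x|)\,e^{i\Phi_p^\eps(t,|x|)/\eps}
+\O(\eps^\infty)\quad\text{in }C([0,T];H^\infty).
\end{equation}
The real phases $\Phi_\pm^\eps$ and the profile $\sum c_p^\eps e^{ip\theta}$
are smooth in $(\eps,t,r,\theta)$ up to $\eps=0$. The functions
$a_\pm=c^0_{\pm1}$ and $v_\pm=\d_r\Phi^0_\pm$ solve the Whitham system
\eqref{eq:whitham}. There are times $0<T_c<T_c'\le T$ such that the sets
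$\{a_\pm(t)>0\}$ are disjoint for $t\le T_c$, and overlap for $T_c<t<T_c'$.
\end{theorem}

Before $T_c$, each shell obeys \eqref{eq:euler}. At time $T_c$, two particles
with different velocities meet, so $T^*\le T_c$. Theorem~\ref{theo:two}
therefore provides a continuation of the limit past the breakdown of
\eqref{eq:euler}. Its Wigner measure (see \cite{GMMP} for this notion) is
$\sum|c_p^0|^2dx\otimes\delta(\xi-\nabla\Phi^0_p)$, and charges radial
velocities only. We show that there are other continuations. Denote by
$\xi_{\tan}$ the component of $\xi$ orthogonal to $x$.

\begin{theorem}\label{theo:non}
Let $n\ge2$, let Assumption~\ref{assu:shells} hold with $\eta$ small enough,
and let $t_1\in\,]T_c,T_c'[$. There exists $E_1>0$ such that for all
$E\in[0,E_1]$, one can find data $a_0^\eps=a_0+\O(\eps^\infty)$ in $\mathcal S$
with the following properties. The solution to \eqref{eq:nls} is defined on
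$[0,t_1]$, it satisfies \eqref{eq:two} on $[0,t]$ for every $t<t_1$, and
$u^\eps(t_1)$ has a unique Wigner measure $\mu_E$, with
\[
\int|\xi_{\tan}|^2\,\mu_E(dx,d\xi)=E .
\]
\end{theorem}

For $n\le3$ and $\lambda=1$, smooth solutions are global, and we infer:

\begin{corollary}\label{coro:non}
If in addition $n\le3$, there is one family $a_0^\eps=a_0+\O(\eps^\infty)$ such
that for \emph{every} $t\in\,]T_c,T_c'[$, the family $(u^\eps(t))_\eps$ has at
least two Wigner measures.
\end{corollary}

\begin{remark}
Thus the uniqueness of the Wigner measure proved in \cite{AC} is lost as soon
as the shells meet, even if the full asymptotic expansion of $a_0^\eps$ is
prescribed. The instabilities of \cite{Ca} occur before $T^*$, are caused by
perturbations of polynomial size, and affect the phase of $u^\eps$. See also
\cite{CFMS} for examples in which the initial Wigner measure does not determine
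the later ones. The limitations of our results are discussed in
\S\ref{sec:remarks}.
\end{remark}

\subsection{Scheme of the proof of Theorem~\ref{theo:shadow}}
Linearize the nonlinearity at $U$:
\[
|U|^2w+2U\RE(\overline Uw).
\]
The first term preserves the $L^2$ norm, so all exponential growth comes from
the second one. That term is the product of $U$ by a \emph{real} function.
Hence it could be cancelled by a small external potential, if we were allowed
to add one.

The equation supplies this potential by itself. A weak wave $b$ crossing the
support of $U$ creates the term $2|b|^2U$. If $b$ is the sum of two free plane
waves with wave vectors $\xi$ and $\xi+k$, then $|b|^2$ contains a beat
$e^{i(k\cdot x-\omega t)}$, with $\omega=\xi\cdot k+|k|^2/2$. When $n\ge2$, we
can prescribe $(\omega,k)$ and still take $\xi$ as large as we please, by
adding to it a vector orthogonal to $k$. Such fast waves are hardly disturbed
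by $U$. With polynomially many pairs, we realize all the Fourier modes of the
desired potential below a cut-off $K$. The modes above $K$ need not be
cancelled, thanks to the local smoothing effect. The mean value of $|b|^2$ only
rotates the phase of $U$. Finally, the amplitudes of the waves are found by a
fixed point argument, over the whole time interval at once.

Steering low frequencies through the interaction of high ones is classical in
control theory, where the high frequencies are driven by a force \cite{AS,Sa}.
The same transfer underlies the very weak solutions of M.~Christ \cite{Ch}.
Here the waves are free, and come from smooth initial data.

For Theorems~\ref{theo:two} and \ref{theo:non}, it then suffices to construct
\emph{formal} solutions. In \S\ref{sec:two} we follow Whitham's method
\cite{Wh}, with complex amplitudes as in \cite{Gr98} to cope with vacuum. In
\S\ref{sec:non} we insert a layer in time along a transverse instability, in
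the spirit of \cite{Gr00,RT}. This instability is the four-wave mixing which is
familiar in Bose--Einstein condensates \cite{De}.

\section{Preliminaries}\label{sec:prelim}

Theorem~\ref{theo:shadow} follows from a statement with no semi-classical
parameter.

\begin{proposition}\label{prop:quant}
Let $n\ge2$, and let $s>n/2$ be an integer. There exists $N$ such that the
following holds for all $M\ge N$ and $0<\tau\le1$. Let $U$ be smooth on
$[0,\tau]\times\R^n$ and supported in $\{|x|\le1\}$. Assume that its
derivatives of order at most $N$ are bounded by $M$, and that
\[
R:=i\d_tU+\tfrac12\Delta U-\lambda|U|^2U\quad\text{satisfies}\quad
\|R\|_{L^1([0,\tau];H^s)}\le M^{-N}.
\]
Then $i\d_tu+\frac12\Delta u=\lambda|u|^2u$ has a solution
$u\in C([0,\tau];H^\infty)$ such that $u(0)\in\mathcal S$ and
\[
\|u-U\|_{L^\infty([0,\tau];H^s)}+\|\langle x\rangle^s(u-U)(0)\|_{H^s}\le 1/M .
\]
\end{proposition}

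\begin{proof}[Proof of Theorem~\ref{theo:shadow}]
Suppose that the supports lie in $\{|x|\le\ell\}$, and set
$U(t,x)=\ell\eps^{-1}U^\eps(\ell^2t/\eps,\ell x)$, for
$t\le\tau=\eps T^\eps/\ell^2$. For each $s$, the proposition applies for small
$\eps$, with $M$ a sufficiently large power of $1/\eps$. Undoing the scaling,
we get a solution for which both norms above are at most $\eps^s$, as soon as
$\eps\le\eps_s$. It remains to let $s=s(\eps)$ tend to infinity slowly enough.
\end{proof}

Until the end of \S\ref{sec:proof}, we fix $s$, and set
\[
m=8(s+n),\qquad J=m+1 .
\]
The letter $C$ denotes constants depending on $n$ and $s$ only. Since $M$ is
large, multiplicative constants are absorbed into powers of $M$. Norms in time
are taken on $[0,\tau]$. We fix $\chi\in C_0^\infty(\{|x|<2\})$, equal to $1$
on the unit ball, and we set
\[
V=e^{-2i\lambda It}U,\qquad
\mathcal P_0=i\d_t+\tfrac12\Delta-\lambda|V|^2,
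\]
where the constant $I\in[0,1]$ will be chosen later.

\begin{lemma}\label{lem:unitary}
Let $|\sigma|\le J$. The solution to $\mathcal P_0w=F$, $w(0)=0$, satisfies
\[
\|w\|_{L^\infty H^\sigma}+\|\chi w\|_{L^2H^{\sigma+1/2}}
+\|\d_tw\|_{L^1H^{\sigma-2}}\le M^C\|F\|_{L^1H^\sigma}.
\]
\end{lemma}

\begin{proof}
The propagator is unitary on $L^2$. A spatial derivative of $w$ solves the same
equation, with a source involving derivatives of lower order only. By
induction, the propagator has norm at most $M^C$ on $H^J$, in both directions
of time. Duality and interpolation yield the bound for the first term. The
third one is read from the equation. For the second one, recall the local
smoothing estimate \cite{CS}:
\[
\|\chi e^{it\Delta/2}f\|_{L^2([0,1];H^{\sigma+1/2})}\le C\|f\|_{H^\sigma}.
\]
Apply it to Duhamel's formula, with source $F+\lambda|V|^2w$.
\end{proof}

Let $q$ be defined on $[0,\tau]\times\R^n$ and supported in $\{|x|\le1\}$.
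Extend it by zero for $\tau<t\le1$, and expand it on
$[0,1]\times[-\pi,\pi]^n$ in the orthogonal basis $e^{i(k\cdot x-\omega t)}$,
where $\omega\in2\pi\Z$ and $k\in(\Z+\frac12)^n$. The shift by $\frac12$
ensures that $|k|\ge\frac12$. Denote the coefficients by $\widehat q(\nu)$,
$\nu=(\omega,k)$, and set
\[
\Lambda=\{\nu:\ |k|\le K,\ |\omega|\le K^6\},\qquad
\Pi q=\sum_{\nu\in\Lambda}\widehat q(\nu)\,e^{i(k\cdot x-\omega t)} .
\]
If $q$ is real, then so is $\Pi q$. The next lemma says that cancelling
$\Pi\RE(\overline Vw)$ is enough to remove the exponential growth.

\begin{lemma}\label{lem:loop}
Let $K=M^{C_0}$, with $C_0$ large enough, and
\[
\mathcal Pw=\mathcal P_0w-2\lambda V(1-\Pi)\RE(\overline Vw).
\]
For $|\sigma|\le J$ and $F\in L^1H^\sigma$, the problem $\mathcal Pw=F$,
$w(0)=0$, has a unique solution $w=\mathcal P^{-1}F\in C([0,\tau];H^\sigma)$
with $\d_tw\in L^1H^{\sigma-2}$, and
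\[
\|w\|_{L^\infty H^\sigma}+\|\chi w\|_{L^2H^{\sigma+1/2}}
\le K\|F\|_{L^1H^\sigma}.
\]
\end{lemma}

\begin{proof}
Let $G\in L^1H^\sigma$, and $q=\RE(\overline V\mathcal P_0^{-1}G)$. Write
$\|G\|$ for $\|G\|_{L^1H^\sigma}$. Since $q$ is supported inside the cube, its
Sobolev norms are equivalent to those given by its Fourier coefficients.
Lemma~\ref{lem:unitary} yields
\[
\sum_{\omega}\sum_{|k|>K}|k|^{2\sigma}|\widehat q(\nu)|^2
\le CK^{-1}\|q\|^2_{L^2H^{\sigma+1/2}}\le K^{-1}M^C\|G\|^2 .
\]
It also shows that $q$ has bounded variation in time, with values in
$H^{\sigma-2}$. After an integration by parts in $t$, we obtain
\[
\sum_{|\omega|>K^6}\sum_{|k|\le K}|k|^{2\sigma}|\widehat q(\nu)|^2
\le\sum_{|\omega|>K^6}\frac{K^4M^C}{\omega^2}\|G\|^2\le K^{-2}M^C\|G\|^2 .
\]
Therefore, $G\mapsto2\lambda V(1-\Pi)q$ has norm at most
$M^CK^{-1/2}\le\frac12$ on $L^1H^\sigma$. We find $G=\mathcal P_0w$ by a
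Neumann series, and conclude by Lemma~\ref{lem:unitary}.
\end{proof}

\section{Proof of Proposition~\ref{prop:quant}}\label{sec:proof}

Let $K$ be as in Lemma~\ref{lem:loop}, and set
\[
\Xi=K^{C_1},\qquad \alpha=\Xi^{-m},\qquad I=\alpha^2\,\#\Lambda .
\]
The exponent $C_1$ is large and will be fixed last; the constants $C$ below do
not depend on it. Note that $\#\Lambda\le K^C$. Since $\alpha$ is a fixed power
of $M$, we can take $N$ so large that $\|R\|_{L^1H^s}\le\alpha^3$.

\subsection{The fast waves}
Number the elements of $\Lambda$ by $j(\nu)\in\{1,\dots,\#\Lambda\}$. For
$\nu=(\omega,k)$, pick a unit vector $k^\perp$ orthogonal to $k$. This is the
only place where $n\ge2$ is used. Define
\[
\xi_\nu=10\,j(\nu)\,\Xi\,k^\perp+\Big(\omega-\frac{|k|^2}{2}\Big)\frac{k}{|k|^2},
\qquad \xi_\nu'=\xi_\nu+k .
\]
Then
\begin{equation}\label{eq:beat}
\xi'_\nu-\xi_\nu=k,\qquad \tfrac12|\xi'_\nu|^2-\tfrac12|\xi_\nu|^2=\omega .
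\end{equation}
Both vectors have length $10j(\nu)\Xi+\O(K^6)$. Consequently, the following
vectors have length between $\Xi$ and $K^C\Xi$: each of the
$\xi_\nu,\xi'_\nu$; the sum of any two of them; the difference of two of them
associated with different indices $\nu$.

Let $g=e^{it\Delta/2}\exp(-|x|^2/2\Xi^4)$, which is a Gaussian of width
$\Xi^2$. The functions
\[
e_\xi(t,x)=e^{i(\xi\cdot x-|\xi|^2t/2)}\,g(t,x-t\xi)
\]
solve the free Schr\"odinger equation. The derivatives of $g$ are uniformly
bounded, and $\|g(t)\|_{H^s}\le C\Xi^n$. Moreover, for $|\xi|\le K^C\Xi$,
\begin{equation}\label{eq:env}
|g(t,x-t\xi)-1|\le K^C\Xi^{-2}\quad\text{if }|x|\le1,\ 0\le t\le1 .
\end{equation}
To a function $w$ we associate
\begin{equation}\label{eq:b}
b=b[w]=\alpha\sum_{\nu\in\Lambda}\big(e_{\xi_\nu}+\beta_\nu e_{\xi'_\nu}\big),
\qquad \beta_\nu=-\frac{\widehat q(\nu)}{2\alpha^2},\quad q=\RE(\overline Vw).
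\end{equation}
Assume that $|\beta_\nu|\le1$. By \eqref{eq:beat} and \eqref{eq:env}, the part
of $|b|^2$ which is diagonal in $\nu$ is equal, for $|x|\le1$, to
\begin{equation}\label{eq:diag}
I-\Pi q+\alpha^2\sum_\nu|\beta_\nu|^2+\O(K^C\alpha^2\Xi^{-2}).
\end{equation}
All the other terms in $|b|^2$, and all the terms in $b$ and $b^2$, oscillate
with a spatial frequency of size between $\Xi$ and $K^C\Xi$. They will be
handled by Peetre's inequality:
\begin{equation}\label{eq:peetre}
\|e^{i\xi\cdot x}G\|_{H^\sigma}\le C|\xi|^\sigma\|G\|_{H^J},
\qquad|\sigma|\le J,\ |\xi|\ge1 .
\end{equation}

\subsection{The fixed point}
We look for $u=V+b[w]+w$, with $w(0)=0$. We have
\[
i\d_tV+\tfrac12\Delta V=\lambda|V|^2V+2\lambda IV+e^{-2i\lambda It}R .
\]
Expanding the cubic term, we see that $u$ is a solution if and only if
\begin{equation}\label{eq:w}
\mathcal Pw=F[w]:=\lambda(F_1+F_2+F_3+F_4)-e^{-2i\lambda It}R,
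\end{equation}
where
\begin{align*}
F_1&=2|V|^2b+V^2\overline b,&
F_2&=2V\big(|b|^2-I+\Pi q\big)+\overline Vb^2,\\
F_4&=|b+w|^2(b+w),&
F_3&=2V\big(2\RE(\overline bw)+|w|^2\big)+\overline V(2bw+w^2).
\end{align*}
We equip $X=C([0,\tau];H^s)$ with the norm
\[
\|w\|_X=\frac{\|w\|_{L^\infty H^{-J}}}{\alpha^2\,\Xi^{-1/3}}
+\frac{\|\chi w\|_{L^2L^2}}{\alpha\,\Xi^{-2/5}}
+\frac{\|w\|_{L^\infty H^s}}{\alpha^{3/4}}\cdot
\]
The first term controls the coefficients $\beta_\nu$. The second one says that
the fast waves are little distorted on the support of $V$. The third one takes
care of the cubic terms.

Let $\|w\|_X\le2$. Since $\alpha^{1/4}=\Xi^{-2(s+n)}$, we have, for $C_1$
large,
\begin{gather*}
|\beta_\nu|\le K^C\alpha^{-2}\|w\|_{L^\infty H^{-J}}\le K^C\Xi^{-1/3}\le1,\\
\|b\|_{L^\infty L^\infty}\le K^C\alpha,\qquad
\|b\|_{L^\infty H^s}\le K^C\alpha\,\Xi^{s+n}\le\alpha^{3/4}.
\end{gather*}
By \eqref{eq:peetre},
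\[
\|F_1\|_{L^1H^\sigma}\le K^C\alpha\,\Xi^\sigma,\qquad|\sigma|\le J .
\]
For $\sigma=-J$, the right hand side is $K^C\alpha^2\Xi^{-1}$. From
\eqref{eq:diag}, \eqref{eq:peetre} and the bound on $\beta_\nu$, we get
\[
\|F_2\|_{L^1H^{-J}}\le K^C\alpha^2\,\Xi^{-2/3}.
\]
Since $L^1+L^2\subset H^{-J}$, and $\chi=1$ on the support of $V$,
\[
\|F_3\|_{L^1H^{-J}}\le K^C\big(\alpha\|\chi w\|_{L^2L^2}
+\|\chi w\|_{L^2L^2}^2\big)\le K^C\alpha^2\,\Xi^{-2/5}.
\]
Finally, $H^s$ is an algebra, and $\|V\Pi q\|_{L^\infty H^s}\le K^C\alpha^2$, so
\[
\|F_2\|_{L^1H^s}+\|F_3\|_{L^1H^s}\le K^C\alpha^{3/2},\qquad
\|F_4\|_{L^1H^s}\le C\alpha^{9/4}\le\alpha^2\,\Xi^{-1}.
\]
Altogether,
\begin{gather*}
\|F[w]\|_{L^1H^{-J}}\le K^C\alpha^2\,\Xi^{-2/5},\qquad
\|F[w]\|_{L^1H^{-1/2}}\le K^C\alpha\,\Xi^{-1/2},\\
\|F[w]\|_{L^1H^s}\le K^C\alpha\,\Xi^s .
\end{gather*}
Lemma~\ref{lem:loop}, with $\sigma=-J$, $-\frac12$ and $s$, yields
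\[
\|\mathcal P^{-1}F[w]\|_X\le K^C\Xi^{-1/15}\quad\text{for }\|w\|_X\le2 .
\]
We now fix $C_1$ so that the right hand side is at most $1/K$.

The map $w\mapsto\mathcal P^{-1}F[w]$ is a polynomial of degree three on the
real Banach space $X$. Restricting it to lines, and using the equivalence of
norms on cubic polynomials of one variable, we see that its Lipschitz constant
on the unit ball is at most $C/K$. Hence it has a fixed point $w$ in that ball.

The function $u=V+b[w]+w$ is an exact solution. Its initial value $U(0)+b(0)$
belongs to $\mathcal S$, so $u\in C([0,\tau];H^\infty)$ by propagation of
regularity. We have $\|V-U\|_{L^\infty H^s}\le\alpha$, hence
$\|u-U\|_{L^\infty H^s}\le3\alpha^{3/4}$. Moreover,
$\|\langle x\rangle^sb(0)\|_{H^s}\le K^C\alpha\,\Xi^{3s+n}\le\alpha^{1/2}$.
This proves Proposition~\ref{prop:quant}. \qed

\section{Proof of Theorem~\ref{theo:two}}\label{sec:two}

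In view of Theorem~\ref{theo:shadow}, we only have to construct an approximate
solution of the form \eqref{eq:two}. For radial phases $\Phi_\pm$, set
\[
v_p=\d_r\Phi_p,\qquad \kappa=\frac{v_+-v_-}{2},\qquad
\Omega_p=\d_t\Phi_p+\frac12v_p^2 ,
\]
where the indices $\pm$ stand for $\pm1$. Then
\begin{equation}\label{eq:Omega}
\Omega_p=\frac{1+p}{2}\Omega_++\frac{1-p}{2}\Omega_-+\frac{p^2-1}{2}\kappa^2 .
\end{equation}
Let $c=\sum_{p\ \mathrm{odd}}c_pe^{ip\theta}$ and $\mathcal N(c)=|c|^2c$. The
function $\sum c_pe^{i\Phi_p/\eps}$ solves the equation in \eqref{eq:nls}
provided that, for all odd $p$,
\begin{equation}\label{eq:profile}
\Omega_pc_p+\mathcal N(c)_p=i\eps\,\mathcal T_pc_p+\frac{\eps^2}{2}\Delta c_p,
\qquad \mathcal T_p=\d_t+v_p\d_r+\frac12\Delta\Phi_p .
\end{equation}
We denote by $c^\perp$ the part of $c$ corresponding to $|p|\ge3$.

\subsection{Periodic waves}
For $\eps=0$, \eqref{eq:profile} is invariant under the transformations
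\begin{equation}\label{eq:sym}
c_p\mapsto e^{i(\gamma+p\gamma')}c_p\quad(\gamma,\gamma'\in\R),
\qquad c_p\mapsto\overline{c_p}.
\end{equation}

\begin{lemma}\label{lem:wave}
For small $z=(z_+,z_-)\in\C^2$ and $\kappa$ close to $1$, there exist
\[
Q(z,\kappa)=z_+e^{i\theta}+z_-e^{-i\theta}+\O(|z|^3),\qquad
h_\pm(z,\kappa)=|z_\pm|^2+2|z_\mp|^2+\O(|z|^4),
\]
with $Q_{\pm1}=z_\pm$ and $h_\pm$ real, such that
$\Omega_pQ_p+\mathcal N(Q)_p=0$ for all odd $p$ when $\Omega_\pm=-h_\pm$. These
functions are smooth in $(z,\kappa,\theta)$. Under \eqref{eq:sym}, $Q$ is
equivariant and $h_\pm$ are invariant.
\end{lemma}

\begin{proof}
Let $\Omega_\pm$ be small real parameters, and $c_{\pm1}=z_\pm$. For $|p|\ge3$,
we have $\Omega_p\ge p^2/4$. By the implicit function theorem in $H^2(\T)$, the
equations with $|p|\ge3$ have a unique small solution $c^\perp=\O(|z|^3)$,
which is real analytic in $(z,\kappa,\Omega_\pm)$. It is smooth in $\theta$ by
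elliptic regularity, and equivariant by uniqueness. The first symmetry in
\eqref{eq:sym} rotates $z_+$ and $z_-$ independently. Hence
$\mathcal N(c)_{\pm1}=z_\pm\widetilde h_\pm$, where $\widetilde h_\pm$ is an
analytic function of $(|z_+|^2,|z_-|^2,\kappa,\Omega_\pm)$. It is real by the
second symmetry, and $\widetilde h_\pm=|z_\pm|^2+2|z_\mp|^2+\O(|z|^4)$. The
remaining equations $\Omega_\pm=-\widetilde h_\pm$ are solved by the implicit
function theorem.
\end{proof}

\subsection{The modulation system}
We seek formal power series in $\eps$, of the form $c=Q(z,\kappa)+\eps d$ with
$d=d^\perp$. The amplitudes $z_\pm$ are complex, which leaves us free to impose
\begin{equation}\label{eq:eik}
\d_t\Phi_\pm+\tfrac12v_\pm^2+h_\pm(z,\kappa)=0 .
\end{equation}
Then \eqref{eq:profile} becomes
\begin{equation}\label{eq:d}
\Omega_pd_p+\big(\mathcal N'(Q)d\big)_p=i\,\mathcal T_pQ_p+\eps(\cdots),
\end{equation}
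where the dots stand for a polynomial in $\eps$, $Q$, $d$ and their
derivatives, with smooth coefficients.

Since $\mathcal N'(Q)=\O(|z|^2)$, the equations with $|p|\ge3$ determine $d$.
We substitute the result into the equations with $p=\pm1$, and differentiate
\eqref{eq:eik} in $r$. At leading order, we get the following system for
$Y=(z_+,v_+,z_-,v_-)$:
\begin{equation}\label{eq:whitham}
\left\{
\begin{aligned}
&\d_tz_\pm+v_\pm\d_rz_\pm+\frac{z_\pm}{2}\Big(\d_rv_\pm+\frac{n-1}{r}v_\pm\Big)
=\O(|z|^4)\,\d_{t,r}Y+\frac{\O(|z|^5)}{r},\\
&\d_tv_\pm+v_\pm\d_rv_\pm+\d_r\big(|z_\pm|^2+2|z_\mp|^2\big)=\O(|z|^3)\,\d_rY .
\end{aligned}
\right.
\end{equation}
Here each $\O$ denotes a smooth function of $Y$. Solving for $\d_tY$, we write
the system as
\[
\d_tY+A(Y)\d_rY=r^{-1}B(Y),
\]
where $B=0$ when $z=0$. It is invariant under the rotations of $z_+$ and of
$z_-$. It is also invariant under $z\mapsto\overline z$, because at leading
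order \eqref{eq:d} is preserved by
$(Q_p,d_p)\mapsto(\overline{Q_p},-\overline{d_p})$. The constant
$Y_0=(0,1,0,-1)$ is a solution.

\begin{lemma}\label{lem:hyp}
For $Y$ close to $Y_0$ with $z_\pm=a_\pm\in\R$, the matrix $A(Y)$, acting on
$(\C\times\R)^2=\R^6$, has a positive symmetrizer which is smooth in $Y$.
\end{lemma}

\begin{proof}
By the invariance under conjugation, $A(Y)$ preserves the imaginary parts of
$z_\pm$ on the one hand, and the four remaining components on the other hand.
On the imaginary parts, it has two distinct real eigenvalues, close to $\pm1$.
On the other components, it is equal to
\[
\begin{pmatrix}
v_+&a_+/2&0&0\\ 2a_+&v_+&4a_-&0\\ 0&0&v_-&a_-/2\\ 4a_+&0&2a_-&v_-
\end{pmatrix}+\O(|a|^3).
\]
Let $\pi_+(Y)$ be the spectral projector associated with the two eigenvalues
close to $1$. The images by $\pi_+$ of the first two basis vectors form a basis
of its range. In this basis, $A(Y)$ has the matrix
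\[
\begin{pmatrix}v_+&a_+/2\\2a_+&v_+\end{pmatrix}+\O(|a|^2).
\]
The invariance under $a_+\mapsto-a_+$ shows that the off-diagonal entries of
this matrix are odd in $a_+$. They are therefore equal to $a_+m_1$ (upper) and
$a_+m_2$ (lower), with smooth functions $m_1=\frac12+\O(|a|)$ and
$m_2=2+\O(|a|)$. Thus $\diag(m_2,m_1)$ symmetrizes this block, including at the
zeroes of $a_+$. The eigenvalues close to $-1$ are treated in the same way.
\end{proof}

\subsection{The approximate solution}
Take the real data $Y_{\mid t=0}=(\eta f_+,1,\eta f_-,-1)$. For small $\eta$,
the theory of symmetrizable hyperbolic systems (see e.g.\ \cite{Ta}) gives a
smooth real solution $Y^{(0)}=Y_0+\O(\eta)$ to \eqref{eq:whitham} on $[0,T]$.
The speeds of propagation are less than $2$. Hence $Y^{(0)}-Y_0$ is supported
in a compact subset of $\{r>1\}$, and the singularity of $1/r$ plays no role.

At order $\eps^j$, $j\ge1$, the coefficient $Y^{(j)}$ solves the linearization
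of \eqref{eq:whitham} at $Y^{(0)}$, with a source determined by the previous
orders. Then $d^{(j)}$ is given by \eqref{eq:d}. By Lemma~\ref{lem:hyp}, these
linear systems have smooth solutions with $Y^{(j)}_{\mid t=0}=0$. Their sources
vanish outside the region $\{\operatorname{dist}(r,\mathcal I_+\cup\mathcal
I_-)\le2t\}$, and so do the solutions. The phases are obtained by integrating
\eqref{eq:eik} in time, from $\Phi_\pm(0,r)=\pm r$; then $\d_r\Phi_\pm=v_\pm$.

Let us check the initial value. Near any given point, one of the functions
$f_\pm$ vanishes identically, say $f_-$. The transformations
$c_p\mapsto e^{i(p-1)\gamma}c_p$ preserve the formal equations, and they fix
the data near this point. By local uniqueness at each order, they fix the
formal solution there for small $t$. So $c_p=0$ there for $p\ne1$. Hence
$c_{\mid t=0}=\eta(f_+e^{i\theta}+f_-e^{-i\theta})$, to all orders.

Borel's lemma now gives functions $\Phi_\pm^\eps$ and $c^\eps$, smooth in
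$\eps$, with these Taylor series, and with the same supports and initial
values. The sum
\[
U_0^\eps=\sum_{p\ \mathrm{odd}}c_p^\eps\,e^{i\Phi_p^\eps/\eps}
\]
satisfies Assumption~\ref{assu:app} on $[0,T]$, and
$U_0^\eps(0)=a_0e^{i\phi_0/\eps}$. Theorem~\ref{theo:shadow} yields
\eqref{eq:two}.

Finally, by the invariance under $a_+\mapsto-a_+$, every term in the equation
for $a_+$ contains either $a_+$ or a derivative of $a_+$. This equation can
thus be written as $\d_ta_++s_+\d_ra_+=\ell_+a_+$, where $s_+$ and $\ell_+$ are
smooth, and $s_+=1+\O(\eta)$. The same holds for $a_-$, with $s_-=-1+\O(\eta)$.
So $a_\pm\ge0$, and $\{a_\pm(t)>0\}$ is an interval transported with the speed
$s_\pm$. The two intervals meet at a time $T_c<T$. We choose $T_c'$ so that for
$T_c<t<T'_c$, each of them contains an endpoint of the other. \qed

\section{Proof of Theorem~\ref{theo:non}}\label{sec:non}

Fix $t_1\in\,]T_c,T_c'[$. On the intersection of the two intervals,
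$a_+(t_1)-a_-(t_1)$ changes sign. Hence there is a point $x_*$ such that
\[
a_+(t_1,|x_*|)=a_-(t_1,|x_*|)=:a_*>0,\qquad a_*=\O(\eta).
\]
Choose a smooth function $\psi$ near $x_*$, homogeneous of degree zero, such
that $|\nabla\psi(x_*)|$ is equal to the value of $\kappa$ at $(t_1,|x_*|)$ and
$\eps=0$. Set $\Phi_{p,l}=\Phi_p^\eps+l\psi$. We look for an approximate
solution
\begin{equation}\label{eq:layer}
U^\eps=U_0^\eps+\sum_{p+l\ \mathrm{odd}}w_{p,l}\Big(t,x,\frac{t-t_1}{\eps}\Big)
e^{i\Phi_{p,l}/\eps}.
\end{equation}
In this section, $s\le0$ denotes the fast time. We set
$w=\sum w_{p,l}e^{i(p\theta+l\vartheta)}$, and all functions on $\T^2$ have
their spectrum in $\{p+l\text{ odd}\}$. This property is preserved by
$\mathcal N$. Since $\nabla\psi\cdot\nabla\Phi_p^\eps=0$, the equation for $w$
is
\begin{equation}\label{eq:wlayer}
\begin{aligned}
i\d_sw_{p,l}={}&\Big(\Omega_p+\frac{l^2}{2}|\nabla\psi|^2\Big)w_{p,l}
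+\big(\mathcal N(c^\eps+w)-\mathcal N(c^\eps)\big)_{p,l}\\
&-i\eps\Big(\d_t+\nabla\Phi_{p,l}\cdot\nabla+\frac12\Delta\Phi_{p,l}\Big)w_{p,l}
-\frac{\eps^2}{2}\Delta w_{p,l}.
\end{aligned}
\end{equation}
For $\eps=0$, it is an equation on $\T^2$ in which $(t,x)$ is a parameter:
\begin{equation}\label{eq:frozen}
\d_sw=Lw+\mathcal R(w),\qquad L=-i\mathcal H,\qquad
\mathcal Hw=\mathcal Dw+2|Q|^2w+Q^2\overline w .
\end{equation}
Here $\mathcal D$ is the Fourier multiplier
$\Omega_p+\frac{l^2}{2}|\nabla\psi|^2$, and $\mathcal R$ gathers the quadratic
and cubic terms. The operator $\mathcal H$ is $\R$-linear, and symmetric for
the real inner product of $L^2(\T^2)$.

\subsection{A transverse instability}

\begin{lemma}\label{lem:dich}
Let $\eta$ be small. For $(t,x)$ near $(t_1,x_*)$, there is a projector
$P\ne0$ of finite rank, smooth in $(t,x)$, which commutes with $L$ and vanishes
on the functions independent of $\vartheta$. For every odd $\sigma\ge1$, we
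have in operator norm on $H^\sigma(\T^2)$,
\[
\|e^{sL}P\|\le C_\sigma e^{3a_*^2s/2}\quad(s\le0),\qquad
\|e^{sL}(1-P)\|\le C_\sigma e^{a_*^2s/2}\quad(s\ge0).
\]
\end{lemma}

\begin{proof}
At $(t_1,x_*)$, we have $\Omega_+=\Omega_-$, by the symmetry
$\theta\mapsto-\theta$. By Lemma~\ref{lem:wave} and \eqref{eq:Omega},
$\mathcal H=\mathcal H_0+a_*^2\mathcal H_1+\O(a_*^4)$. Here the remainder is a
bounded operator, $\mathcal H_0$ is the multiplier
$\frac{\kappa^2}{2}(p^2+l^2-1)$, and
\[
\mathcal H_1w=-3w+(2+2\cos2\theta)(2w+\overline w).
\]
The kernel of $\mathcal H_0$ is spanned over $\C$ by $e^{\pm i\theta}$,
$\cos\vartheta$ and $\sin\vartheta$. For all the other modes, $p^2+l^2\ge5$.
Let $P_0$ be the orthogonal projector onto this kernel. Let $P_1$ be the Riesz
projector of (the complexification of) $L$ associated with the unit circle.
Then $P_1=P_0+\O(a_*^2)$, and the restriction of $L$ to the range of $P_1$ is
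conjugate to $a_*^2(L_1+\O(a_*^2))$, with $L_1=-iP_0\mathcal H_1P_0$.

On $y_+e^{i\theta}+y_-e^{-i\theta}$, the operator $L_1$ acts by
$y_\pm\mapsto-i(2\RE y_\pm+4\RE y_\mp)$, which is nilpotent. On
$y\cos\vartheta$ and on $y\sin\vartheta$, it acts by
$y\mapsto-i(y+2\overline y)$, whose eigenvalues are $\pm\sqrt3$. So for small
$a_*$, the eigenvalues of $L$ in the unit disc lie within $a_*^2/10$ of $0$ or
of $\pm\sqrt3a_*^2$. Let $P$ be the Riesz projector associated with those close
to $\sqrt3a_*^2$. The operator $L$ preserves the functions independent of
$\vartheta$, and has no such eigenvalue on them. This gives the required
properties of $P$, and the two bounds on the range of $P_1$.

If $P_1w=0$, then $\|P_0w\|_{L^2}\le Ca_*^2\|w\|_{L^2}$. Consequently,
$\langle\mathcal Hw,w\rangle\ge\|w\|_{H^1}^2/C$. This quadratic form is
conserved, so $e^{sL}(1-P_1)$ is uniformly bounded on $H^1$. Commuting with
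powers of $L$, we get the same result on $H^\sigma$ for odd $\sigma$.

When $(t,x)$ stays close to $(t_1,x_*)$, the variation of $\mathcal H$ is
smooth and small as an operator from $H^{\sigma+2}$ to $H^\sigma$. The
projectors, the location of the eigenvalues and the coercivity therefore
persist.
\end{proof}

\subsection{The layer}
Let $\mathcal E^\sigma$ be the space of continuous functions from
$]-\infty,0]$ to $H^\sigma(\T^2)$ such that
$\sup_se^{-a_*^2s}\|w(s)\|_{H^\sigma}<\infty$. By Lemma~\ref{lem:dich}, the
operator
\[
\mathcal GF(s)=\int_{-\infty}^se^{(s-s')L}(1-P)F(s')\,ds'
-\int_s^0e^{(s-s')L}PF(s')\,ds'
\]
is bounded on $\mathcal E^\sigma$. For $F\in\mathcal E^\sigma$, the function
$\mathcal GF$ is the only solution in $\mathcal E^\sigma$ to $\d_sw=Lw+F$ with
$Pw(0)=0$.

Fix a smooth function $e$ on $\T^2$ such that $Pe\ne0$ near $(t_1,x_*)$, and
$\zeta\in C_0^\infty(\R^n)$, nonzero and supported near $x_*$. For small
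$\delta\ge0$, the equation
\[
w^{(0)}=\delta\,\zeta(x)\,e^{sL}Pe+\mathcal G\mathcal R(w^{(0)})
\]
has a unique small solution in $\mathcal E^3$, by contraction. It solves
\eqref{eq:frozen}, depends continuously on $\delta$, and satisfies
\begin{equation}\label{eq:Pw}
Pw^{(0)}(0)=\delta\,\zeta(x)Pe .
\end{equation}
For the same reason, the linearized problem
\begin{equation}\label{eq:lin}
\d_sw=Lw+\mathcal R'(w^{(0)})w+F,\qquad Pw(0)\ \text{given},
\end{equation}
has a unique solution in $\mathcal E^3$, for every $F\in\mathcal E^3$.

These solutions belong to $\mathcal E^\infty=\bigcap\mathcal E^\sigma$, as soon
as $F$ does. Indeed, fix $\sigma$. For large $s_0$, the same contractions work
in the analogue of $\mathcal E^\sigma$ on $]-\infty,-s_0]$, with the
finite-dimensional datum $Pw(-s_0)$ prescribed. By uniqueness, they give the
same solutions. On $[-s_0,0]$, regularity is propagated by the equation.

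The solutions are also smooth in $(t,x)$. Their difference quotients solve
equations of the type \eqref{eq:lin}, with a source which costs two derivatives
in $(\theta,\vartheta)$. This loss is harmless in $\mathcal E^\infty$, and the
argument can be iterated.

Now expand \eqref{eq:wlayer} in powers of $\eps$. The coefficient $w^{(j)}$,
$j\ge1$, must solve \eqref{eq:lin}. Its source is a polynomial, with smooth
coefficients and no constant term, in $w^{(0)},\dots,w^{(j-1)}$, their
conjugates and their derivatives in $(t,x,\theta,\vartheta)$. This source
belongs to $\mathcal E^\infty$, and we take $Pw^{(j)}(0)=0$. By induction, all
the $w^{(j)}$ are smooth in $(t,x)$ with values in $\mathcal E^\infty$, and
vanish for $x$ outside the support of $\zeta$.

Let $w$ be a Borel sum of $\sum\eps^jw^{(j)}$. It is defined for $t$ near
$t_1$, and we multiply it by a cut-off function of $t$ equal to $1$ near $t_1$.
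Where the cut-off differs from $1$, we have $s\le-1/(C\eps)$, so the resulting
error is exponentially small. Hence \eqref{eq:layer} satisfies
Assumption~\ref{assu:app} on $[0,t_1]$. Moreover,
$U^\eps(0)=a_0e^{i\phi_0/\eps}$, and $U^\eps-U_0^\eps=\O(\eps^\infty)$ on
$[0,t]$ for each $t<t_1$.

\subsection{End of the proof}
Let $u^\eps$ be given by Theorem~\ref{theo:shadow}. At a given point, the
gradients of the phases $\Phi_{p,l}$ are pairwise distinct. The Wigner measure
of $u^\eps(t_1)$ is therefore
\[
\mu=\sum_{p,l}\big|\big(Q+w^{(0)}(0)\big)_{p,l}\big|^2\,dx\otimes
\delta\big(\xi-\nabla\Phi^0_p-l\nabla\psi\big),
\]
where all functions are evaluated at $t=t_1$. Since $\nabla\psi$ is tangential
and $\nabla\Phi_p^0$ is radial,
\[
\int|\xi_{\tan}|^2d\mu=\int|\nabla\psi|^2\sum_{p,l}l^2\,
|w^{(0)}_{p,l}(0)|^2\,dx .
\]
This quantity is continuous in the parameter $\delta$, and vanishes for
$\delta=0$. It is positive for $\delta>0$: by \eqref{eq:Pw} and
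Lemma~\ref{lem:dich}, $w^{(0)}(0)$ depends on $\vartheta$ wherever
$\zeta\ne0$. Theorem~\ref{theo:non} follows. \qed

\begin{proof}[Proof of Corollary~\ref{coro:non}]
Equation \eqref{eq:wlayer} does not involve $t_1$. Keeping the same profile
$w$, with $\delta>0$, we may thus replace $t_1$ in \eqref{eq:layer} by any
$t_2$ in a small segment around $t_1$. The bounds are uniform in $t_2$, so
$t_2$ may depend on $\eps$.

Cover $]T_c,T_c'[$ by countably many such segments $S_j$. Choose pairwise
disjoint segments $S_{j,i}\subset\,]0,1]$, which tend to $0$ as $i\to\infty$
for each $j$, and which avoid some sequence of values of $\eps$ tending to $0$.
For $\eps\in S_{j,i}$, use the $j$-th profile, where $\eps\mapsto t_2(\eps)$
maps $S_{j,i}$ onto $S_j$. For the other values of $\eps$, use the data of
Theorem~\ref{theo:two}.

For each $j$, Theorem~\ref{theo:shadow} gives data $a_0+\O(\eps^\infty)$ on
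$\bigcup_iS_{j,i}$. After discarding finitely many $S_{j,i}$, the first $j$
seminorms of $a_0^\eps-a_0$ are at most $\eps^j$ there. The whole family then
satisfies $a_0^\eps=a_0+\O(\eps^\infty)$. For every $t\in\,]T_c,T_c'[$, there
is a sequence $\eps\to0$ along which $t_2(\eps)=t$ and the Wigner measure
charges non-radial velocities. Along another sequence, it does not.
\end{proof}

\section{Further remarks}\label{sec:remarks}

\subsection{About higher powers}
For the nonlinearity $|u|^{2\sigma}u$ of \cite{AC}, with $\sigma$ an integer,
the terms in the expansion at $V$ which matter in \S\ref{sec:proof} are
\[
|V|^{2\sigma}w+\sigma|V|^{2\sigma-2}V\big(2\RE(\overline Vw)+(\sigma+1)|b|^2\big).
\]
The beats can still cancel the unstable term. But for $\sigma\ge2$, the mean
intensity $I$ is no longer removed by a rotation of the phase. The same proof
therefore requires an approximate solution $V$ of the equation with the extra
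term $\sigma(\sigma+1)I|V|^{2\sigma-2}V$. We do not know whether
Theorem~\ref{theo:shadow} holds for $\sigma\ge2$ without such an assumption.

\subsection{About the domain}
For $n=1$, the wave vector $\xi$ is determined by the beat $(\omega,k)$, and
cannot be taken large. On a torus, the fast waves never leave the support of
$U^\eps$. Our proof covers neither case.

\subsection{About the strength of non-uniqueness}
Theorem~\ref{theo:non} and Corollary~\ref{coro:non} concern the Wigner measure
at a given time. For each $\eps$, the solutions that we compare are shown to
differ by an amount of order one only during a time of order $\eps$, and we do
not follow the unstable one any further. We have not proved that the
time-averaged Wigner measure, or the weak limit of $|u^\eps|^2$, can be
non-unique.

The $\O(\eps^\infty)$ perturbation is also essential in our statements. For the
exact data $a_0^\eps=a_0$, the solution is radial, so its Wigner measures charge
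radial velocities only; whether it satisfies \eqref{eq:two} remains open.

\end{document}
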